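\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\BB}{\mathbb B}
\newcommand{\e}{\mathbf e}
\newcommand{\bc}{\mathbf c}
\newcommand{\hb}{\bar h}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\dist}{dist}

\title{Conditional corner growth models under multi-point\\ upper large deviation events}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a class of growth models that contains exponential last passage percolation, ASEP, $q$-TASEP, and zero range processes for which no exact formulas are known. We condition on the growth being late at an arbitrary collection of space-time points. We show that the conditioned history up to time $N$ is, within an error $N^{1/3+\ve}$, a deterministic function of a single random walk kept below an explicit barrier. For finitely many macroscopic constraints we deduce the rate function, a conditional law of large numbers, and the joint limit of the fluctuations, which is built from independent Brownian bridges. The proofs use time reversal and monotone couplings.
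\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

Write $\N=\{1,2,\dots\}$ and $\e=(1,1)$, and order $\R^2$ coordinatewise. A \emph{diagram} is a set $A=\{(n,y)\in\Z^2:y\le h_n\}$, where $h:\Z\to\Z\cup\{\pm\infty\}$ is nonincreasing. Its elements are \emph{boxes}, $h_n$ is the height of row $n$, and the numbers $h_{n-1}-h_n$ are the \emph{gaps}. We identify $A$ with the region $\{(x,y)\in\R^2:y\le h_{\lceil x\rceil}\}$. Let $O=\{n\le0\}\cup\{y\le 0\}$. A \emph{partition} is a diagram obtained by adding finitely many boxes to $O$.

\begin{definition}[Growth process]\label{def:model}
Let $g:\{0,1,\dots\}\to[0,1]$ satisfy $g(0)=0$ and $g(\infty):=\lim_k g(k)=1$. Suppose that, for some $\kappa\in(0,1)$, the increments $d_k=g(k)-g(k-1)$ obey
\begin{equation}\label{eq:ratio}
0\le d_{k+1}\le\kappa d_k,\qquad k\ge1 .
\end{equation}
Let $q\ge0$ and $p=q+1$. In the growth process $A(t)$, each finite $h_n$ increases by one at rate $p\,g(h_{n-1}-h_n)$ and decreases by one at rate $q\,g(h_n-h_{n+1})$. Unless we say otherwise, $A(0)=O$. We assume one of the following.
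\begin{itemize}
\item[(E)] $g(k)=1$ for all $k\ge1$, and $q\ge0$ is arbitrary. Here we choose $\kappa\ge q/p$.
\item[(Z)] $q=0$, and $g$ is arbitrary.
\end{itemize}
\end{definition}

In case (E) the particles $h_n-n$ perform ASEP with step initial condition. In case (Z) the gaps form a zero range process from the class of \cite{BKS}, that is, queues in series with state-dependent service rates. The choice $g(k)=1-\kappa^k$ gives $q$-TASEP, and for general $g$ no exact solution is known. In the model common to (E) and (Z), the time $\mathcal L(v)$ at which the box $v$ is added is the exponential last passage time to $v$.

Put $g(k)!=g(1)\cdots g(k)$. For $\vp\in[0,1)$ consider the gap distribution
\begin{equation}\label{eq:gap}
\PP(\omega=k)=\frac{\vp^k}{g(k)!\,Z(\vp)},\qquad k\ge0,
\end{equation}
with normalization $Z(\vp)$. Its mean $\rho=\rho(\vp)$ increases from $0$ to $\infty$. We write $\vp(\rho)$ for the inverse function and $\chi(\rho)$ for the variance. In case (E), $\vp=\rho/(1+\rho)$ and $\chi=\rho(1+\rho)$. Set
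\[
\hb(t,x)=\sup_{\rho\ge0}\,[t\vp(\rho)-\rho x],\qquad S_t=\{(x,y):x\le0\text{ or }y\le\hb(t,x)\},\qquad C_t=\R^2\setminus S_t .
\]
The unconditioned diagram $A(t)$ is close to $S_t$. The upper tail of a passage time corresponds to slow growth, and the following is known about it.
\begin{itemize}
\item The one-point rate function was found for exponential last passage percolation (LPP) in \cite{Joh}, and for ASEP, in part of the range, in \cite{DZ}. Path-level large deviations were studied in \cite{Jen,Var,QT} for TASEP, in \cite{DDV} for the directed landscape, and in \cite{Ag} for LPP.
\item Limit shapes under conditioning at one or several points were obtained for the KPZ equation in \cite{GH,LT} and for the directed landscape in \cite{DT}.
\item Brownian bridge fluctuations under conditioning at one point were obtained for the KPZ fixed point in \cite{LW} and for geodesics and polymer paths in \cite{GHZ}. Baik, Cordaro and Tripathi \cite{BCT} obtained them for exponential LPP, and this was continued in \cite{BT,DS}.
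\end{itemize}

The fluctuation results just listed concern one conditioning point in an exactly solvable model. The purpose of this paper is to remove both restrictions. We allow any number of conditioning points, at any times, in any model of Definition \ref{def:model}.

\subsection{A random walk description of the conditional process}

For a partition $\eta$ with row heights $\eta_n$, let
\[
W(\eta)=\prod_{n\ge1}\frac1{g(\eta_n-\eta_{n+1})!}.
\]
For a region $B$ containing finitely many partitions, let $\nu_B$ be the probability measure on them that is proportional to $W$. It describes a random walk with steps \eqref{eq:gap} kept inside $B$, and in case (E) it is the uniform measure. For two regions we write $A-C=\{a-c:a\in A,\ c\in C\}$ and
\[
\dist(A,A')=\inf\{m\ge0: A\subset A'+m\e,\ A'\subset A+m\e\}.
\]

\begin{thm}[Random walk description]\label{thm:main}
Fix $\ve,K>0$. There is $c>0$ such that the following holds for all large $N$. Let $0\le k\le N^K$, let $(s_i,v_i)\in[0,N]\times\N^2$ for $1\le i\le k$, and let $(s_0,v_0)=(0,\e)$. Define
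\begin{equation}\label{eq:EB}
E=\bigcap_{i=1}^k\{v_i\notin A(s_i)\},\qquad B=\bigcap_{i=0}^k\,(v_i-\e+S_{N-s_i}).
\end{equation}
Then the process conditioned on $E$ can be coupled with a partition $\eta$ of law $\nu_B$ so that, for every $s\in[0,N]$,
\[
\PP\Big(\dist\big(A(s),\,\eta-C_{N-s}\big)>N^{1/3+\ve}\Big)\le e^{-N^c}.
\]
\end{thm}

In case (Z), $E$ is the joint upper tail event $\{\mathcal L(v_i)>s_i\text{ for all }i\}$. The map $\eta\mapsto\eta-C_u$ is the deterministic Hopf--Lax evolution run backward for time $u$. Nothing is assumed about the positions of the constraints or the size of $\PP(E)$. The theorem therefore also covers moderate deviations and conditioning along curves. The exponent $1/3$ is that of the unconditioned fluctuations in the solvable cases.

\subsection{Conditional law of large numbers}

Fix $k$ points $(\sigma_i,x_i,y_i)\in(0,\infty)^3$, put $(\sigma_0,x_0,y_0)=(0,0,0)$, and let
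\[
E_N=\bigcap_{i=1}^k\big\{h_{\lceil Nx_i\rceil}(N\sigma_i)<Ny_i\big\}.
\]
The results are expressed through the functions
\begin{equation}\label{eq:H}
a_i(\rho)=y_i+\rho x_i-\sigma_i\vp(\rho),\qquad a=\min_{0\le i\le k}a_i,\qquad H(t,x)=\max_{\rho\ge0}\,[a(\rho)+t\vp(\rho)-\rho x].
\end{equation}

\begin{thm}[Conditional law of large numbers]\label{thm:LLN}
For all $t,x>0$, conditionally on $E_N$, we have $N^{-1}h_{\lceil Nx\rceil}(Nt)\to H(t,x)$ in probability. Moreover,
\begin{equation}\label{eq:rate}
\lim_{N\to\infty}\frac1N\log\PP(E_N)=-\int_0^1\max_{0\le i\le k}\Big(\sigma_i-\frac{y_i+x_i\rho(\vp)}{\vp}\Big)\,\dd\vp .
\end{equation}
\end{thm}

\subsection{Conditional fluctuations}

For $\rho>0$ let
\[
\Xi(\rho)=\{x_i-\sigma_i\vp'(\rho):\ 0\le i\le k,\ a_i(\rho)=a(\rho)\}.
\]
This set is a single point for all but finitely many $\rho$, and then we put $\BB_\rho=0$. Otherwise let $\BB_\rho$ be a Brownian bridge from $0$ to $0$ on $[\min\Xi(\rho),\max\Xi(\rho)]$, with variance $\chi(\rho)$ per unit length, conditioned to be nonpositive at the remaining points of $\Xi(\rho)$. These bridges are independent. Let $R(t,x)$ be the set of maximizers in the definition of $H(t,x)$.

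\begin{thm}[Conditional fluctuations]\label{thm:fluc}
Conditionally on $E_N$, as $N\to\infty$,
\[
\frac{h_{\lceil Nx+w\sqrt N\rceil}(Nt+\tau\sqrt N)-NH(t,x)}{\sqrt N}\ \longrightarrow\ \max_{\rho\in R(t,x)}\Big[\BB_\rho\big(x-t\vp'(\rho)\big)-\rho w+\vp(\rho)\tau\Big]
\]
in the sense of finite-dimensional distributions, indexed by $w,\tau\in\R$ and by $t,x>0$ with $H(t,x)>0$.
\end{thm}

Thus every flat piece of the conditional limit shape carries one Brownian bridge, which is constant along the characteristics of that piece. Where several flat pieces meet, one sees the maximum of the corresponding terms. No genericity assumption on the points is needed.

\subsection{Comparison with one-point conditioning in exponential LPP}

In case (Z) we have $\{\mathcal L(n,y)\le s\}=\{h_n(s)\ge y\}$. Hence, if $y=H(t,x)>0$, Theorem \ref{thm:fluc} gives
\[
\frac{\mathcal L(\lceil Nx+w\sqrt N\rceil,\lceil Ny+w'\sqrt N\rceil)-Nt}{\sqrt N}\longrightarrow\min_{\rho\in R(t,x)}\frac{w'+\rho w-\BB_\rho(x-t\vp'(\rho))}{\vp(\rho)} .
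\]
Take exponential LPP with one constraint satisfying $\sigma_1>(\sqrt{x_1}+\sqrt{y_1})^2$, and put $z=1-\vp$. There are two flat pieces, given by the two roots of $x_1/z+y_1/(1-z)=\sigma_1$. After its interval is rescaled to $[0,1]$, each $\BB_\rho/\vp$ is a standard bridge multiplied by $|x_1/z^2-y_1/(1-z)^2|^{1/2}$. These are the two bridges and the constants of \cite{BCT}. On the segment from the origin to $(x_1,y_1)$ both roots belong to $R(t,x)$. The minimum of two terms is their half-sum minus the absolute value of their half-difference, and these two quantities are correlated unless the two constants agree. This accounts for the correlation observed in \cite{BCT}.

We condition on inequalities, whereas \cite{BCT} conditions on an equality; see \cite{BT} for the relation between the two. Our results do not resolve the scale $N^{1/3}$, on which \cite{BT} finds Tracy--Widom and BBP limits.

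\subsection{Method of proof and outline of the paper}

Reversing time shows that the conditional law of $A(N)$ is $W(\eta)$ times a probability $w(\eta)$ for the reversed dynamics. The event $E$ is decreasing for the forward dynamics, and its reversal is decreasing for the reversed dynamics. Applying the Harris inequality in each direction of time gives matching upper and lower bounds for the history in terms of $A(N)$. It then remains to show that $w(\eta)$ hardly changes, \emph{in ratio}, when a box well inside $B$ is added to $\eta$. This is the main step, and it rests on a bound for the influence of one box that holds conditionally on the trajectory.

Several ingredients come from earlier work. Time reversal underlies \cite{Jen,Var}. For TASEP on the exponential scale, \cite{QT} identified the cost of a deviation from a wedge with a random walk entropy, attained by backward evolution. Convex hulls appear in \cite{GH,LT,DT}. The geometric estimate in Section \ref{sec:box} adapts the label processes of \cite{BS10,BKS}, and an approximate variational formula for ASEP appears in \cite{ACH}. Lemma \ref{lem:laplace} is a form of the identity of \cite{Rains,EJS}, which was used for ASEP in \cite{LS}.

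Section \ref{sec:rev} contains the reversal formulas, and Section \ref{sec:misc} two auxiliary lemmas. Section \ref{sec:box} bounds the influence of one box. Section \ref{sec:wedge} gives uniform estimates for the unconditioned process. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and Theorems \ref{thm:LLN} and \ref{thm:fluc} in Section \ref{sec:fluc}.

The constants $c,C>0$ may change from line to line. An event has \emph{overwhelming probability} if it fails with probability at most $e^{-N^c}$ for large $N$, uniformly in the parameters. This property survives intersections of polynomially many events.

\section{Conditional distributions}\label{sec:rev}

\subsection{Definitions}

The \emph{backward dynamics} is obtained by exchanging $p$ and $q$. We denote its law by $\PP^*$.

We construct both dynamics from Poisson clocks attached to \emph{lines}, which are either the rows or the diagonals $\{y-n=x\}$. Each line has addition rings and removal rings, at rates $p$ and $q$ for the forward dynamics. Each ring has a uniform mark $U\in(0,1]$. At an addition ring, the first box $(n,y)$ of the line outside the diagram is added if $y=h_n+1$ and $U\le g(h_{n-1}-h_n)$. At a removal ring, the last box $(n,y)$ of the line inside the diagram is removed if $y=h_n$ and $U\le g(h_n-h_{n+1})$. Unless we say otherwise, we use diagonals in case (E) and rows in case (Z).

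With either choice every update preserves inclusion. Indeed, if $A\subset A'$ and $v\notin A'$ is added to $A$, then the relevant gap in $A'$ is at least that in $A$, so $v$ is added to $A'$ too. Removals are similar. Hence the diagram at any time increases with the initial diagram and with the addition rings, and decreases with the removal rings. We use the Harris inequality \cite[Theorem 20.4]{LP}: two events that are both decreasing in this order on the rings are positively correlated.

For a box $v$, let $O^v=v-\e+O$ be the largest diagram not containing $v$, and let $Q^v=\{z\le v\}$ be the smallest diagram containing $v$. Taking complements and reflecting through a point exchanges the two dynamics. In particular, the backward evolution of $Q^v$ satisfies
\begin{equation}\label{eq:reflect}
Q^v(u)\overset{d}{=}\{z\in\Z^2:\ v+\e-z\notin A(u)\}.
\end{equation}

\subsection{Formula for the conditional distribution}

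In the setting of Theorem \ref{thm:main}, let $A^*$ be the backward process and put
\[
E^*=\{v_i\notin A^*(N-s_i)\text{ for }0\le i\le k\},\qquad w(\eta)=\PP^*_\eta(E^*).
\]
The condition for $i=0$ says that $A^*(N)=O$. The event $E^*$ is decreasing, and $w$ is nonincreasing.

\begin{prop}\label{prop:rev}
For every partition $\eta$ we have $\PP(E,\ A(N)=\eta)=e^{-N}W(\eta)w(\eta)$. Given $E$ and $A(N)=\eta$, the process $(A(N-u))_{0\le u\le N}$ has law $\PP^*_\eta(\,\cdot\mid E^*)$.
\end{prop}

\begin{proof}
If $\eta'$ is $\eta$ with one box added in row $n$, then $W(\eta)g(\eta_{n-1}-\eta_n)=W(\eta')g(\eta'_n-\eta'_{n+1})$. So the forward rate of any jump, times the weight of its starting state, equals the backward rate of the opposite jump, times the weight of its starting state. Put $\Sigma=\sum_{n\ge1}g(\eta_n-\eta_{n+1})$. The total rate out of $\eta$ is $p+(p+q)\Sigma$ for the forward dynamics and $q+(p+q)\Sigma$ for the backward dynamics. These differ by $1$. Hence the density of a forward path from $O$ to $\eta$ is $e^{-N}W(\eta)$ times the backward density of the reversed path.
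\end{proof}

\subsection{Formula for two-sided initial conditions}

By \emph{two-sided data with parameters $(\theta,\lambda)$} we mean that $h_0=0$ and that the gaps $h_{n-1}-h_n$ are independent with law \eqref{eq:gap}, where $\vp=\vp_-:=e^{\theta+\lambda/2}$ for $n\le0$ and $\vp=\vp_+:=e^{\theta-\lambda/2}$ for $n\ge1$. Here $\lambda$ may have either sign, and $\vp_\pm<1$.

\begin{lem}\label{lem:laplace}
For the forward process from such data,
\[
\log\EE\, e^{-\lambda h_n(t)}\le-\int_{\theta-\lambda/2}^{\theta+\lambda/2}\big(te^{\vartheta}-n\rho(e^\vartheta)\big)\,\dd\vartheta .
\]
\end{lem}

\begin{proof}
Keep only the rows $-J,\dots,J$, where $J>|n|$. In the rates, replace $g(h_{-J-1}-h_{-J})$ by $\vp_-$ and $g(h_J-h_{J+1})$ by $\vp_+$. Consider the measure
\[
\pi(h)=\vp_-^{h_{-J}}\vp_+^{-h_J}\prod_{-J<i\le J}\frac1{g(h_{i-1}-h_i)!}.
\]
It relates the forward and backward rates just as $W$ did above, and the total rates now differ by $\vp_--\vp_+$. Hence the forward semigroup satisfies $\pi P_t=e^{-t(\vp_--\vp_+)}\pi$.

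We evaluate both sides on $\{h_n=0\}$. Write $Z_\pm=Z(\vp_\pm)$. Then $\pi\{h_n=0\}=Z_-^{J+n}Z_+^{J-n}$. The restriction of $\pi$ to $\{h_0=j\}$ is $(Z_-Z_+)^Je^{\lambda j}$ times the law of the two-sided data raised by $j$. Summing over $j$ gives $\pi P_t\{h_n=0\}=(Z_-Z_+)^J\,\EE\,e^{-\lambda h_n(t)}$. Thus
\[
\EE\,e^{-\lambda h_n(t)}=e^{-t(\vp_--\vp_+)}(Z_-/Z_+)^n
\]
in the finite system. Since $\frac{\dd}{\dd\vartheta}\log Z(e^\vartheta)=\rho(e^\vartheta)$, this is the stated bound with equality. The rates are bounded, so $h_n(t)$ converges in law as $J\to\infty$, and Fatou's lemma finishes the proof.
\end{proof}

\section{Miscellaneous lemmas}\label{sec:misc}

The strict concavity in the first lemma is known \cite{BS07}. We need it with uniform bounds.

\begin{lem}\label{lem:flux}
Uniformly in $\rho>0$, with $\theta=\log\vp$,
\begin{gather*}
\vp\asymp\frac\rho{1+\rho},\qquad 1-\vp\asymp\frac1{1+\rho},\qquad \vp'\asymp\frac1{(1+\rho)^2},\qquad-\vp''\asymp\frac1{(1+\rho)^3},\\
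\vp-\rho\vp'\asymp\frac{\rho^2}{(1+\rho)^2},\qquad \frac{\dd\rho}{\dd\theta}=\chi\asymp\rho(1+\rho),\qquad\frac{\dd^2\rho}{\dd\theta^2}\asymp\rho(1+\rho)^2 .
\end{gather*}
Also $\PP(\omega\ge j)\le Ce^{-cj/(1+\rho)}$ under \eqref{eq:gap}.
\end{lem}

\begin{proof}
By \eqref{eq:ratio}, $1/g(k)!$ increases to a finite limit at a geometric rate. So $(1-\vp)Z(\vp)$ is analytic near $[0,1]$ and positive on it, and $\rho(\vp)-\vp/(1-\vp)$ is analytic near $[0,1]$. All the claims follow from this once we know that $\dd^2\rho/\dd\vp^2>0$ on $[0,1)$. At $0$ this derivative equals $4/(g(1)g(2))-2/g(1)^2$, which is positive because $g(2)<2g(1)$.

For $\rho>0$ we show equivalently that $\vp''(\rho)<0$. Differentiating \eqref{eq:gap} gives $\frac{\dd^2}{\dd\rho^2}\EE f(\omega)=\chi^{-2}\EE[f(\omega)P(\omega)]$ for a monic quadratic polynomial $P$. Since $\EE1$ and $\EE\omega$ are affine in $\rho$, the polynomial $P$ is orthogonal to affine functions, so it has two positive roots. Interpolate $g$ linearly, and let $\ell$ be the affine function equal to $g$ at these roots. By concavity $(g-\ell)P\le0$, with strict inequality at some integer. As $\vp=\EE g(\omega)$, we get $\vp''<0$.
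\end{proof}

\begin{lem}\label{lem:couple}
\begin{enumerate}
\item[(a)] Let $B^-\subset B^+\subset B^-+j\e$ be partitions. Let $f\ge0$ be a nonincreasing function of partitions with $f(O)>0$, with $f(\eta)=0$ unless $\eta\subset B^+$, and with $f(\eta\cup B^-)=f(\eta)$. If $X$ has law proportional to $Wf$ and $Y\sim\nu_{B^-}$, there is a coupling with $Y\subset X\subset Y+j\e$.
\item[(b)] Let $B,B'$ be partitions and let $\bc\in\Z^2$ satisfy $\bc\le0$ and $\bc+B'\subset B$. Then $Y\sim\nu_B$ and $Y'\sim\nu_{B'}$ can be coupled so that $\bc+Y'\subset Y$.
\item[(c)] Let $X,Y$ be nonincreasing integer sequences on a finite interval, with fixed endpoint values and with laws proportional to $\prod1/g(\mathrm{gap})!$, both restricted to lie below the same nonincreasing barrier. If $0\le X-Y\le j$ at both endpoints, there is a coupling with $Y\le X\le Y+j$.
\end{enumerate}
\end{lem}

\begin{proof}
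The dynamics with both clock rates equal to $1$ is reversible for $W$. We use its moves as proposals, and we accept all removals.

For (a), use diagonal clocks, which commute with translation by $\e$. The chain $X$ accepts the addition of $v$ with probability $f(X\cup\{v\})/f(X)$. This is $1$ if $v\in B^-$ and $0$ if $v\notin B^+$. The chain $Y$ accepts it exactly when $v\in B^-$. Both chains are finite, irreducible, and reversible for the required laws. If $Y$ adds $v\notin X$, then $X$ proposes $v$ by monotonicity, and accepts it. If $X$ adds $v\notin Y+j\e$, then $Y$ proposes $v-j\e$, which lies in $B^-$, and accepts it. Removals preserve both inclusions. Start both chains from $O$ and let time tend to infinity along a subsequence.

The same argument proves (b). For (c), use row clocks, which commute with vertical translation, and start from the lowest admissible sequences.
\end{proof}

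\section{The influence of one box}\label{sec:box}

In this section all diagrams follow the backward dynamics with the same clocks. The next proposition says that an extra box $v$ has an effect only where the evolution of $Q^v$ nearly reaches. It is important that the bound holds conditionally on the trajectories.

\begin{prop}\label{prop:box}
Let $A$ be a translate of a partition, and let $v\notin A$ be such that $A'=A\cup\{v\}$ is a diagram. Put $Q=Q^v$. For all $u\ge0$ and $L\in\N$, almost surely,
\[
\PP^*\Big(z-L\e\notin Q(u)\text{ for some }z\in A'(u)\setminus A(u)\ \Big|\ A(\cdot),Q(\cdot)\Big)\le Ce^{-c\sqrt L}.
\]
\end{prop}

\begin{proof}
\emph{Step 1: Heights along lines.}
In case (Z) the height of row $x$ is $h_x$. In case (E) the height of diagonal $x$ is $\max\{n:(n,n+x)\in A\}$. It drops by one from $x$ to $x+1$ exactly when site $x$ carries a particle. A ring on diagonal $x$ moves a particle between sites $x-1$ and $x$, to the left for a removal and to the right for an addition.

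In both cases a ring on line $x$ changes only the height at $x$. The rule is monotone in the heights at $x-1,x,x+1$, and it commutes with adding a constant. So a ring changes the height difference of two diagrams at $x$ by at most one. It can increase this difference only if the difference is larger at a neighboring line, and decrease it only if the difference is smaller at a neighboring line.

Let $D_x(u)\in\Z\cup\{+\infty\}$ be the height of $A(u)$ minus that of $Q(u)$. Initially $D$ is nonincreasing up to the line of $v$, equals $-1$ there, and is nondecreasing afterwards. By the previous paragraph, the sets $\{x:D_x(u)\le M\}$ are always finite intervals, and $\mu(u)=\min_xD_x(u)$ is nondecreasing with unit jumps. Let $I(u)$ be the set of lines on which $A'(u)$ is higher than $A(u)$. On these lines it is higher by exactly one. The event in the proposition implies $\max_{x\in I(u)}D_x(u)\ge L$, so it suffices to bound the probability of this.

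From now on we condition on the trajectories of $A$ and $Q$, which have finitely many jumps in bounded time. Call a ring \emph{visible} if it changes $A$ or $Q$, and \emph{hidden} otherwise. The times and types of the visible rings are determined. Their marks are independent, each uniform on the interval of marks that produces the observed outcome. The hidden rings form an independent Poisson process, with the original intensity, on the set of types, times and marks that would change neither diagram.

\emph{Step 2: A geometric bound.}
Fix a time $u_0$ and an integer $M\ge\mu(u_0)$. Let $u_1$ be the time at which $\mu$ first exceeds $M$. For $u_0\le u<u_1$ write $\{D(u)\le M\}=[l(u),r(u)]$. At time $u_0$, start two further diagrams. The diagram $A^-$ is $A(u_0)$ raised by one on the lines $x\ge l(u_0)$, and $A^+$ is $A(u_0)$ raised by one on the lines $x\le r(u_0)$. These are diagrams because $D_{l-1}>D_l$ and $D_{r+1}>D_r$. By Step 1, at later times they are $A(u)$ raised by one on half-lines $[\alpha(u),\infty)$ and $(-\infty,\beta(u)]$. We claim that, for $u_0\le u<u_1$,
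\begin{equation}\label{eq:geom}
\PP^*(\alpha(u)\le x)\le\kappa^{D_x(u)-M}\quad(x<l(u)),\qquad
\PP^*(\beta(u)\ge x)\le\kappa^{D_x(u)-M}\quad(x>r(u)).
\end{equation}

For the first bound put $V_x=\PP^*(\alpha(u)\le x)$, which is nondecreasing in $x$. Put $F_x=\kappa^{D_x-M}$ for $x<l$, and $F_x=1$ for $x\ge l$. We have $V\le F$ at time $u_0$, and we show that this persists. Only rings on line $x$ affect $V_x$ or $F_x$.

\emph{Case (Z).} Let $\omega$ and $\zeta$ be the gaps of $A$ and $Q$ between rows $x$ and $x+1$. At a ring on row $x$, these diagrams jump if $U\le g(\omega)$ and $U\le g(\zeta)$, respectively. The point $\alpha$ never moves right. It moves from $x+1$ to $x$ exactly when $g(\omega-1)<U\le g(\omega)$, and it never enters a row of infinite height. So consider $x<l$ with finite height, and put $i=\omega-\zeta=D_x-D_{x+1}\ge0$. Then $F_x$ cannot decrease. If $i=0$, we always have $V_x\le V_{x+1}\le F_{x+1}=F_x$. If $i\ge1$, then $V_x$ changes only when $A$ jumps and $Q$ does not. Such a ring lowers $D_x$ by one, and it moves $\alpha$ from $x+1$ to $x$ with probability
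\[
\gamma=\frac{d_\omega}{d_{\zeta+1}+\dots+d_\omega}\le\frac{\kappa^{-1}-1}{\kappa^{-i}-1},
\]
by \eqref{eq:ratio}. The new value of $V_x$ is $(1-\gamma)V_x+\gamma V_{x+1}\le F_x(1-\gamma+\gamma\kappa^{-i})\le F_x/\kappa$, which is the new value of $F_x$. For $x\ge l$ the value $F_x=1$ does not change before $u_1$, since $D_x$ can only move toward $D_{x+1}$.

For the second bound, redefine $V_x=\PP^*(\beta(u)\ge x)$, and let $F_x=\kappa^{D_x-M}$ for $x>r$ and $F_x=1$ otherwise. The point $\beta$ never moves right, so $V_x$ never increases. The value $F_x$ decreases only when $D_x\ge M$ and $Q$ jumps while $A$ does not. Then $i=\zeta-\omega=D_{x+1}-D_x\in[1,\infty]$, and $\beta$ moves from $x$ to $x-1$ with probability
\begin{equation}\label{eq:kill}
\gamma=\frac{d_{\omega+1}}{d_{\omega+1}+\dots+d_\zeta}\ge\frac{1-\kappa}{1-\kappa^i}.
\end{equation}
The new value of $V_x$ is $(1-\gamma)V_x+\gamma V_{x+1}\le F_x(1-\gamma+\gamma\kappa^i)\le\kappa F_x$, as required.

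\emph{Case (E).} The second bound follows from the first by transposing the diagrams. For the first, note that $A^-$ is $A$ with the particle at site $\alpha-1$ removed. Each site to the left of $l$ is \emph{full} (occupied in both $A$ and $Q$), \emph{empty} (occupied in neither), or a \emph{discrepancy} (occupied in $A$ only). Let $x<l$. If site $x$ is not a discrepancy, then $F_x=F_{x+1}$, and the bound at $x$ follows from the bound at $x+1$. So let site $x$ be a discrepancy, and consider site $x-1$.
\begin{itemize}
\item If it is empty, then $V_x=V_{x-1}$ and $F_x=F_{x-1}$. Hidden rings on line $x$ do not change $V_x$.
\item If it is full, then $F_x=F_{x-1}$. A visible ring on line $x$ that produces this pattern is a left jump. After it the missing particle of $A^-$ is not at $x-1$, so $V_x=V_{x-1}$. While the pattern lasts, the hidden rings on line $x$ are left jumps, which only decrease $V_x$.
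\item If it is a discrepancy, the pattern cannot be produced by a visible ring on line $x$. While it lasts, all rings on line $x$ are hidden, and $\dot V_x=q(V_{x+1}-V_x)-p(V_x-V_{x-1})$. The same expression in $F$ equals $F_x(1-\kappa)(q/\kappa-p)\le0$.
\end{itemize}
Hence visible rings preserve $V\le F$. Between them, put $G=V-F$ and $\Delta=\sup_x(G_x)_+$. The supremum may be restricted to discrepancies $x<l$, and for these $\dot G_x\le(p+q)(\Delta-G_x)$. By Gronwall's inequality $\Delta$ stays zero. This proves \eqref{eq:geom}.

\emph{Step 3: Disappearance of the extra box.}
If $I(u_0)\subset[l(u_0),r(u_0)]$, then $I(u)\subset[\alpha(u),\beta(u)]$ at later times, by monotonicity. This has two consequences. First, taking $u_0=0$ in \eqref{eq:geom}, we get
\begin{equation}\label{eq:one}
\PP^*\Big(\max_{x\in I(u)}D_x(u)\ge M+j\Big)\le2\kappa^j\qquad\text{whenever }M\ge\mu(u),\ j\ge1 .
\end{equation}

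Second, suppose that $u_1<\infty$. We claim that, given the rings up to time $u_0$,
\begin{equation}\label{eq:two}
\PP^*(I(u_1)=\emptyset)\ge(1-\kappa)^3\qquad\text{on the event } I(u_0)\subset\{D(u_0)\le M\}.
\end{equation}
Just before $u_1$ the set $\{D\le M\}$ is a single line $x$. By \eqref{eq:geom}, each of the events $\alpha\ge x$ and $\beta\le x$ then has probability at least $1-\kappa$. Both are decreasing in the hidden rings and the marks, whose conditional law is a product measure. By the Harris inequality, $I\subset\{x\}$ just before $u_1$ with probability at least $(1-\kappa)^2$. Suppose $I=\{x\}$. In case (E), the occupations of sites $(x-1,x)$ are $(1,0)$ in $A$ and $(0,1)$ in $A'$, so the ring at time $u_1$ makes the two diagrams equal. In case (Z) it does so with the probability \eqref{eq:kill}. This proves \eqref{eq:two}.

Now if $\mu(u)<L/2$, the proposition follows from \eqref{eq:one}. Otherwise let $b=\lfloor\sqrt L\rfloor$ and $J=\lfloor L/(2b)\rfloor$, and let $\tau_j\le u$ be the time at which $\mu$ reaches $jb$, for $0\le j\le J$. By \eqref{eq:one}, the inclusion $I(\tau_j)\subset\{D(\tau_j)\le(j+1)b-1\}$ fails with probability at most $2\kappa^b$. When it holds, \eqref{eq:two} applies with $u_0=\tau_j$, $M=(j+1)b-1$ and $u_1=\tau_{j+1}$. Therefore
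\[
\PP^*(I(u)\ne\emptyset)\le2J\kappa^b+\big(1-(1-\kappa)^3\big)^J\le Ce^{-c\sqrt L}.\qedhere
\]
\end{proof}

We also need the backward evolution of $O$. If $q=0$ it stays at $O$. In case (E) with $q>0$, the weight $(q/p)^{|\eta|}$ is reversible for the backward dynamics, where $|\eta|=|\eta\setminus O|$. This weight is summable, and $|\eta|$ has an exponential tail under it. By monotonicity, for all $u$,
\begin{equation}\label{eq:block}
\PP^*_O(A^*(u)=O)\ge c,\qquad\PP^*_O(|A^*(u)|\ge L)\le Ce^{-cL}.
\end{equation}

\begin{cor}\label{cor:var}
Fix $K,\delta>0$, and let $L\ge N^\delta$ be an integer. The following hold with overwhelming probability.
\begin{enumerate}
\item[(a)] If $\eta$ is a partition with $|\eta|\le N^K$, its backward evolution at time $u$ is contained in
$\big(O\cup\bigcup_{v\in\eta\setminus O}Q^v(u)\big)+L\e$.
\item[(b)] Let $\tilde A$ be a diagram and $z$ a box, and suppose that at most $N^K$ boxes $v\le z+L\e$ lie outside $\tilde A$. Under the forward dynamics, $z\notin\tilde A(t)$ implies that $z+L\e\notin O^v(t)$ for one of these boxes $v$.
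\end{enumerate}
\end{cor}

\begin{proof}
For (a), build $\eta$ from $O$ one box at a time. A box of the evolved diagram either belongs to the evolution of $O$, which is controlled by \eqref{eq:block}, or first appears when some $v$ is added, in which case Proposition \ref{prop:box} applies. For (b), replace $\tilde A$ by the smaller diagram $\tilde A\cap Q^{z+L\e}$ and apply the reflection of (a).
\end{proof}

\section{Asymptotic analysis of the unconditioned process}\label{sec:wedge}

Estimates of the following type are known for ASEP away from the edges of the limit shape \cite{ACG}. We need them up to the edges, and also in case (Z).

\begin{prop}\label{prop:wedge}
For every $\ve>0$ and $t\in[0,N]$, with overwhelming probability, $\dist(A(t),S_t)\le N^{1/3+\ve}$.
\end{prop}

\begin{proof}
Let $m=\lceil N^{1/3+\ve}\rceil$ with $\ve$ small. It suffices to bound the distance by $Cm\log N$.

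Given $\rho>0$, take two-sided data with $\theta=\log\vp(\rho)$ and $|\lambda|=N^{-1/3}/(1+\rho)$. Suppose $0\le n\rho\le CN$. By Lemma \ref{lem:flux}, the integral in Lemma \ref{lem:laplace} differs from $\lambda(t\vp-n\rho)$ by at most $C|\lambda|^3(t+n\rho(1+\rho)^2)\le C$. By Markov's inequality, the process $\tilde h$ from these data satisfies, with overwhelming probability,
\begin{equation}\label{eq:tails}
\tilde h_n(t)>t\vp-n\rho-(1+\rho)m\quad\text{if }\lambda>0,\qquad
\tilde h_n(t)<t\vp-n\rho+(1+\rho)m\quad\text{if }\lambda<0 .
\end{equation}

\emph{Step 1: Lower bound.}
The two-sided data are contained in $O$. For each of the at most $CN$ rows $n\ge1$ with $\hb(t,n+m)>0$, let $\rho$ attain the supremum defining $\hb(t,n+m)$. Then $n\rho\le N$, and the first bound in \eqref{eq:tails} gives $h_n(t)\ge\hb(t,n+m)-m$. Thus, with overwhelming probability,
\begin{equation}\label{eq:lower}
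S_t-(m+1)\e\subset A(t).
\end{equation}

\emph{Step 2: Curvature.}
For the upper bound we pass from time $t$ to time $2t\le N$. Let $\xi=t(\vp'(\rho),\vp(\rho)-\rho\vp'(\rho))$ be the boundary point of $S_t$ with slope $-\rho$, so that $\xi_2+\rho\xi_1=t\vp$. We shall choose large constants $K_1,K_2,K_3$, in this order. Call $\rho$ \emph{regular} if $\xi_1,\xi_2\ge K_3m$. Put
\[
d_*=\frac{K_1\sqrt{mt}}{1+\rho},\qquad \mathcal E(d)=\hb(t,\xi_1+d)-\xi_2+\rho d .
\]
By Lemma \ref{lem:flux}, regularity implies $\sqrt{m/t}\le CK_3^{-1/2}\rho/(1+\rho)^2$. For large $K_3$ it follows that $N^{-1}\le\rho\le N$, that $\rho m\le N$, and that $d_*\ge8K_2m$. It also follows that the slope of $\hb(t,\cdot)$ lies in $[-2\rho,-\rho/2]$ within distance $3d_*$ of $\xi_1$. There the second derivative $1/(t|\vp''|)$ is comparable to $(1+\rho)^3/t$. Since $\mathcal E$ is convex,
\begin{equation}\label{eq:curv}
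\mathcal E(d)\le CK_1^2(1+\rho)m\quad(|d|\le3d_*),\qquad \mathcal E(d)\ge cK_1^2(1+\rho)m\frac{|d|}{d_*}\quad(|d|\ge d_*).
\end{equation}

\emph{Step 3: Doubling the time.}
Let $\rho$ be regular and $0\le M\le N$. We show that, with overwhelming probability,
\begin{equation}\label{eq:double}
A(t)\subset S_t+M\e\quad\Longrightarrow\quad2\xi+(M+(K_2+3)m)\e\notin A(2t).
\end{equation}
At time $t$, start an auxiliary diagram $\tilde A$ from independent two-sided data with $\lambda<0$, translated by $\bc=\lceil\xi+(M+K_2m)\e\rceil$. By Bernstein's inequality and Lemma \ref{lem:flux}, with overwhelming probability its initial height in row $\bc_1+j$ differs from $\bc_2-\rho j$ by at most
\begin{equation}\label{eq:noise}
C(1+\rho)\big[N^{\ve/4}(1+|j|)^{1/2}+N^{-1/3}|j|\big]\le(1+\rho)m\Big(1+\frac{|j|}{d_*}\Big),\qquad|j|\le N^4 .
\end{equation}
For the last inequality, note that the bracket is concave in $|j|$ and is $o(m)$ at $|j|=d_*\le K_1\sqrt{mN}$.

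By \eqref{eq:tails}, the box $z=\bc+\lceil\xi+m\e\rceil$ lies outside $\tilde A(2t)$. The boxes $v\le z+m\e$ outside $\tilde A(t)$ lie within distance $N^4$ of $\bc$ with overwhelming probability, because $N^{-1}\le\rho\le N$. By Corollary \ref{cor:var}(b), one such box $v=\bc+(j,y)$ has the property that $z+m\e$ lies outside the diagram started from $O^v$ at time $t$ and run until time $2t$.

Applying \eqref{eq:lower} to all these diagrams, we obtain $\xi+4m\e-(j,y)\in C_t$. Since $v\notin\tilde A(t)$, this and \eqref{eq:noise} give
\[
\mathcal E(4m-j)<4(1+\rho)m-y-\rho j\le(1+\rho)m\Big(5+\frac{|j|}{d_*}\Big).
\]
For large $K_1$, \eqref{eq:curv} forces $|j|\le2d_*$. Now $v-M\e\ge\xi+K_2m\e+(j,y)$, and the latter point lies above the graph of $\hb(t,\cdot)$ by
\[
K_2(1+\rho)m+y+\rho j-\mathcal E(j+K_2m)\ge(K_2-3-CK_1^2)(1+\rho)m .
\]
This is positive for large $K_2$. So if $A(t)\subset S_t+M\e$, then $v\notin A(t)$. In that case $A(t)\subset O^v$, and hence $z+m\e\notin A(2t)$. This proves \eqref{eq:double}.

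\emph{Step 4: Iteration.}
If $t\ge Cm$, the regular $\rho$ form a nonempty interval. Apply \eqref{eq:double} to its two endpoints and to the regular $\rho$ for which $\xi_1$ is an integer. Every point of $C_{2t}$ is at least $2\xi-Cm\e$ for one of these. So $A(t)\subset S_t+M\e$ implies $A(2t)\subset S_{2t}+(M+Cm)\e$, with overwhelming probability. If $t\le Cm$, then $h_1(t)$ is dominated by a Poisson variable of mean $pt$, so $A(t)\subset O+C'm\e$ with overwhelming probability. At most $C\log N$ doublings complete the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $m=\lceil N^{1/3+\ve/2}\rceil$. By Proposition \ref{prop:wedge} and \eqref{eq:reflect}, for each box $v$ and each $u\le N$, the forward evolution of $O^v$ and the backward evolution of $Q^v$ satisfy
\begin{equation}\label{eq:wedges}
O^v(u)\subset v-\e+S_u+m\e,\qquad Q^v(u)\subset v+(m+1)\e-C_u
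\end{equation}
with overwhelming probability. Both events are decreasing.

\subsection{The final diagram}

Let $B^+$ be the partition formed by $O$ and the boxes of $[1,CN]^2\cap(B+m\e)$. Let $B^-$ be the partition formed by $O$ and the boxes of $B-2m\e$. For large $C$ we have $B^-\subset B^+\subset B^-+3m\e$.

\begin{lem}\label{lem:upper}
Conditionally on $E$, we have $A(N)\subset B^+$ with overwhelming probability.
\end{lem}

\begin{proof}
The event $E$ is decreasing. By the Harris inequality, a decreasing event of overwhelming probability keeps that property under the conditioning. Apply this to the first event in \eqref{eq:wedges}, for the diagrams started from $O^{v_i}$ at the times $s_i$. On $E$ these diagrams contain $A(N)$, so $A(N)\subset B+m\e$. Apply it also to the event that the first row and the first column of $A(N)$ have length at most $CN$. Both lengths are dominated by Poisson variables of mean $pN$.
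\end{proof}

\begin{lem}\label{lem:flat}
For every partition $\eta$ we have $(1-e^{-N^c})w(\eta)\le w(\eta\cup B^-)\le w(\eta)$.
\end{lem}

\begin{proof}
The second inequality is monotonicity. Since $|B^-|\le CN^2$, it suffices to prove the first when a single box $v\in B^-$ is added to $\eta$. We may assume $w(\eta)>0$. Run the backward dynamics from $\eta$, $\eta\cup\{v\}$ and $Q^v$, and condition on the first process satisfying $E^*$.

Put $u_i=N-s_i$, and let $G$ be the event that $v_i-m\e\notin Q^v(u_i)$ for all $0\le i\le k$. Since $v+2m\e\in B$, we have $v-v_i+(2m+1)\e\in S_{u_i}$ for all $i$. So $G$ has overwhelming probability by \eqref{eq:wedges}. It is decreasing, so this remains true under the conditioning, by the Harris inequality.

Suppose that $G$ holds and that the process from $\eta\cup\{v\}$ violates $E^*$. Then for some $i$ the box $v_i$ belongs to that process at time $u_i$, does not belong to the process from $\eta$, and satisfies $v_i-m\e\notin Q^v(u_i)$. Our conditioning is measurable with respect to the trajectory from $\eta$. Hence Proposition \ref{prop:box} bounds the conditional probability of this by $C(k+1)e^{-c\sqrt m}$.
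\end{proof}

Let $f(\eta)=w(\eta\cup B^-)\mathbf 1\{\eta\subset B^+\}$. By Proposition \ref{prop:rev} and the two lemmas, the conditional law of $A(N)$ is within $e^{-N^c}$, in total variation, of the law proportional to $Wf$. Both $f$ and $\mathbf 1\{\eta\subset B\}$ satisfy the hypotheses of Lemma \ref{lem:couple}(a) with $j=3m$. Gluing the two couplings along their common variable $Y$, we obtain $\eta\sim\nu_B$ such that
\begin{equation}\label{eq:final}
\dist(A(N),\eta)\le3m
\end{equation}
with overwhelming probability.

\subsection{The history}

Fix $s\in[0,N]$ and put $u=N-s$. All statements below hold with overwhelming probability conditionally on $E$.

As in Lemma \ref{lem:upper}, the first inclusion in \eqref{eq:wedges} holds for the diagrams started at time $s$ from $O^v$, simultaneously for all boxes $v\in[1,CN]^2$. If such a box is not in $A(s)$, then $A(N)\subset v+(m-1)\e+S_u$, which says that $v+(m-1)\e\notin A(N)-C_u$. The remaining boxes of $\N^2$ lie outside $A(N)$ by Lemma \ref{lem:upper}, and hence outside $A(N)-C_u$. Therefore
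\begin{equation}\label{eq:hist1}
A(N)-C_u\subset A(s)+(m+1)\e .
\end{equation}

For the opposite inclusion, fix a possible value $\zeta\subset B^+$ of $A(N)$. By Corollary \ref{cor:var}(a) and \eqref{eq:wedges}, the decreasing event
\[
A^*(u)\subset\zeta-C_u+(2m+1)\e
\]
has overwhelming probability under $\PP^*_\zeta$. Here we used that $O-C_u$ contains the interior of $O$. By the Harris inequality the same is true under $\PP^*_\zeta(\,\cdot\mid E^*)$. By Proposition \ref{prop:rev}, this is the conditional law of the reversed history. Thus
\begin{equation}\label{eq:hist2}
A(s)\subset A(N)-C_u+(2m+1)\e .
\end{equation}
The map $A\mapsto A-C_u$ does not increase distances. So \eqref{eq:final}, \eqref{eq:hist1} and \eqref{eq:hist2} prove the theorem. \qed

\section{Proofs of Theorems \ref{thm:LLN} and \ref{thm:fluc}}\label{sec:fluc}

\subsection{Setup}

Replacing $N$ by a multiple of $N$, we may assume that all the $\sigma_i$ and all observation times are less than $1$. For $x>0$ let
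\[
b(x)=\min_{0\le i\le k}\,[y_i+\hb(1-\sigma_i,x-x_i)].
\]
The region $B$ of \eqref{eq:EB} is within bounded distance of the region under the graph of $Nb(\cdot/N)$. By Lemma \ref{lem:couple}(a), we may therefore apply Theorem \ref{thm:main} with a partition $\eta$ whose law is proportional to $W$ under the constraint $\eta_n\le Nb(n/N)$.

We have $\inf_{x>0}[b(x)+\rho x]=a(\rho)+\vp(\rho)=:\psi(\rho)$. So the convex minorant of $b$ is
\[
b_*(x)=\sup_{\rho\ge0}\,[\psi(\rho)-\rho x].
\]
The function $\psi$ is the minimum of the strictly concave functions $y_i+\rho x_i+(1-\sigma_i)\vp$. Two of these that are not identical agree at no more than two points, so $\psi$ has finitely many corners. Also $\psi=\vp$ for small and for large $\rho$. It follows that $b_*$ is continuously differentiable, is positive exactly on $(0,x_e)$ with $x_e=\vp'(0)$, and consists there of finitely many pieces of two kinds.
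\begin{itemize}
\item Each corner $\rho$ of $\psi$ gives a \emph{segment} of slope $-\rho$ over the convex hull of $\vp'(\rho)+\Xi(\rho)$. On it, $b=b_*$ exactly at the points of $\vp'(\rho)+\Xi(\rho)$, and $b-b_*$ is at least a constant times the squared distance to this set.
\item The other pieces are closed \emph{arcs}, on which $b_*=b$ has positive curvature. Each segment has an arc on either side.
\end{itemize}
Define $\BB(x)=\BB_\rho(x-\vp'(\rho))$ on the segment of slope $-\rho$, and $\BB=0$ on the arcs.

\begin{prop}\label{prop:walk}
The process $N^{-1/2}(\eta_{\lceil Nx\rceil}-Nb_*(x))$ converges in law to $\BB$, uniformly on compact subsets of $(0,x_e)$.
\end{prop}

\begin{proof}
\emph{Arcs.} Let $x^\circ$ lie on an arc, within a fixed compact subset of $(0,x_e)$. We claim that, with overwhelming probability,
\begin{equation}\label{eq:pin}
-N^{0.47}\le\eta_{\lceil Nx^\circ\rceil}-Nb_*(x^\circ)\le C .
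\end{equation}
The upper bound is the constraint. For the lower bound we compare with a large unconditioned partition.

Let $\ell$ be the tangent to $b_*$ at $x^\circ$, let $-\rho$ be its slope, and write $d=x-x^\circ$. For bounded $d$, we have $b_*-\ell\ge cd^2$ on at least one side of $x^\circ$, and $b_*\ge\ell$ on the other. Say the first side is $d>0$; in the other case change the sign of $\delta d$ below. Put $\delta=N^{-0.27}$ and $T=K_1/\delta$. Let $\Gamma$ be the translate of $\hb(T,\cdot)$ that has slope $-\rho+\delta$ at $x^\circ$ and takes the value $b_*(x^\circ)-K_2\delta^2$ there. For bounded $d$,
\[
\Gamma(x)\le\ell(x)-K_2\delta^2+\delta d+Cd^2/T .
\]
If $K_1$ and $K_2$ are large constants, this is at most $b_*(x)$. Moreover $\Gamma$ is negative once $d$ exceeds a constant. Hence $\Gamma\le b$ on $(0,\infty)$.

The region under $N\Gamma(\cdot/N)$ is a translate of $S_{NT}$ by a vector with negative coordinates. Round this vector down to $\bc\in\Z^2$. By Lemma \ref{lem:couple}(b), we may couple so that $\eta\supset\bc+\eta'$, where $\eta'\sim\nu_{S_{NT}}$. By Theorem \ref{thm:main} with $k=0$ and Proposition \ref{prop:wedge}, both applied with $NT$ in place of $N$, we have $\dist(\eta',S_{NT})\le(NT)^{1/3+\ve}\le N^{0.43}$ with overwhelming probability. As the slope of $\Gamma$ is bounded near $x^\circ$ and $N\delta^2=N^{0.46}$, we obtain \eqref{eq:pin}. A union bound gives it simultaneously for all the rows concerned.

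\emph{Segments.} Condition on the values of $\eta$ at the rows corresponding to the endpoints of the segments. The pieces over different segments are then independent. Consider one of them, on a line $\ell$ of slope $-\rho$. Let $Y^0$ be a walk with independent gaps of mean $\rho$, conditioned to take the values $\lfloor N\ell(n/N)-N^{0.48}\rfloor$ at the two end rows. Let $Y$ be $Y^0$ conditioned to stay below the barrier. By \eqref{eq:pin} and Lemma \ref{lem:couple}(c), we may couple so that $Y\le\eta\le Y+2N^{0.48}$.

The invariance principle for lattice walks conditioned on their endpoint \cite{Lig} shows that $N^{-1/2}(Y^0-N\ell)$ converges to a Brownian bridge with variance $\chi(\rho)$ per unit length. The endpoint conditioning has probability at least $cN^{-1/2}$. So, by Bernstein's inequality, with overwhelming probability
\[
Y^0-N\ell\le N^{0.01}(1+j)^{1/2}-N^{0.48}
\]
at all rows, where $j$ is the distance to the nearer end row. For $j\le cN$ the barrier exceeds $N\ell$ by at least $cj^2/N-C$, which is larger. Thus the barrier constraint holds near the ends.

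Away from the ends, $N^{1/2}(b-\ell)$ is nonnegative, vanishes at the interior contact points, and tends to infinity uniformly outside any neighborhood of them. So, up to an event of probability $o(1)$, the constraint says that $Y^0\le N\ell$ at the interior contact points. The limiting event has positive probability, and its boundary has probability zero. Hence $N^{-1/2}(Y-N\ell)$ converges to $\BB$ on the segment.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fluc}}

The height of the region $\eta-C_u$ above a point $X$ is
\begin{equation}\label{eq:HL}
\sup_{X'>X}\big[\eta_{\lceil X'\rceil}-\hb(u,X'-X)\big].
\end{equation}
By Theorem \ref{thm:main}, $h_{\lceil X\rceil}(N-u)$ lies between the values of \eqref{eq:HL} at $X\pm N^{0.4}$, up to an additive error $N^{0.4}$. It therefore suffices to analyze \eqref{eq:HL} for $X=Nx+w\sqrt N+o(\sqrt N)$ and $u=N(1-t)-\tau\sqrt N$.

For $\rho>0$, the function $x'\mapsto-\rho x'-\hb(1-t,x'-x)$ has maximum $-\rho x-(1-t)\vp(\rho)$, attained only at $x'_\rho=x+(1-t)\vp'(\rho)$. Exchanging suprema gives
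\begin{equation}\label{eq:dual}
\max_{x'\ge x}\,[b_*(x')-\hb(1-t,x'-x)]=H(t,x).
\end{equation}
Suppose $H(t,x)>0$. Then $R(t,x)$ is a compact subset of $(0,\infty)$. The maximizers in \eqref{eq:dual} are the points $x'_\rho$ with $\rho\in R(t,x)$. They lie in $(x,x_e)$, and $b_*$ has slope $-\rho$ at $x'_\rho$.

By Proposition \ref{prop:walk} and the monotonicity of $\eta$, only $X'/N$ in an arbitrarily small neighborhood of these maximizers matters in \eqref{eq:HL}. There $\hb$ is continuously differentiable, with $\partial_t\hb=\vp(\rho)$ and $\partial_x\hb=-\rho$ at $(1-t,x'_\rho-x)$. Realize the convergence in Proposition \ref{prop:walk} almost surely. Then \eqref{eq:HL} equals
\[
NH(t,x)+\sqrt N\max_{\rho\in R(t,x)}\big[\BB(x'_\rho)-\rho w+\vp(\rho)\tau\big]+o(\sqrt N),
\]
jointly for finitely many $(t,x,w,\tau)$. Finally, $\BB(x'_\rho)=\BB_\rho(x-t\vp'(\rho))$. \qed

\subsection{Proof of Theorem \ref{thm:LLN}}

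By Proposition \ref{prop:walk} and monotonicity, $\eta_{\lceil Nx\rceil}/N\to b_*(x)$ in probability, locally uniformly on $(0,\infty)$. The law of large numbers follows from Theorem \ref{thm:main}, \eqref{eq:HL} and \eqref{eq:dual}.

For \eqref{eq:rate}, let $\mathsf s(\rho)=\log Z(\vp(\rho))-\rho\log\vp(\rho)$. This function is concave and increasing, with $\mathsf s(0)=0$, $\mathsf s'=-\log\vp$ and $\mathsf s(\rho)\le C+C\log(1+\rho)$. The total weight of $n$ gaps with sum $\rho n$ is at most $e^{n\mathsf s(\rho)}$. By the local central limit theorem and the law of large numbers, it is at least $e^{n\mathsf s(\rho)-o(n)}$, even if we keep only paths within $o(n)$ of a straight line.

By Proposition \ref{prop:rev}, $\PP(E_N)=e^{-N}\sum_\zeta W(\zeta)w(\zeta)$. Fix a finite grid in $(0,x_e)$. For large $N$, at least half of this sum comes from partitions with rows and columns of length at most $CN$ that are within $o(N)$ of $Nb_*$ at the grid points. We bound $w\le1$ and use the upper bound on weights between consecutive grid points. The two end pieces contribute $e^{N\delta}$, where $\delta\to0$ as the grid approaches $0$ and $x_e$.

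In the other direction, \eqref{eq:block} and the Harris inequality give $w(O)\ge c^{k+1}$. By Lemma \ref{lem:flat}, $w\ge c^{k+1}/2$ on all partitions contained in $B^-$. These include the partitions that follow a fine polygonal approximation of $(b_*-\delta)_+$ to within $o(N)$, for any fixed $\delta>0$. Refining the grid and letting $\delta\to0$ in the two bounds, we obtain
\[
\lim_{N\to\infty}\frac1N\log\PP(E_N)=-1+\int_0^{x_e}\mathsf s(-b_*'(x))\,\dd x .
\]
Substitute $x=\psi'(\rho)$ and integrate by parts twice. The boundary terms vanish because $\psi=\vp$ for small and large $\rho$. The integral becomes
\[
\int_0^\infty \mathsf s'(\rho)\psi'(\rho)\,\dd\rho=\int_0^1\psi(\rho(\vp))\,\frac{\dd\vp}\vp=1+\int_0^1a(\rho(\vp))\,\frac{\dd\vp}{\vp},
\]
which gives \eqref{eq:rate}. \qed

\end{document}
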